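\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\bl}{\bar\ell}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Twisted translation flows in large genus]{Square-Root Cancellation for Twisted\\ Translation Flows in Large Genus}
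\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on every non-hyperelliptic component of a stratum of sufficiently large genus, the twisted ergodic integrals of almost every translation flow are $O(\cT^{1/2+\eps})$, uniformly in the frequency and in the initial point. The exponent $1/2$ is optimal, and the hyperelliptic components must be excluded. Asymptotically optimal H\"older bounds for spectral measures and rates of weak mixing follow.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic Abelian differential $h$ on a compact Riemann surface $M$ of genus $g$ determines a flat metric with cone points and a unit speed vertical flow $(\phi_t)$, which preserves the area. The unit area differentials whose zeros have orders $\kappa=(k_1,\dots,k_\nu)$, $k_i\ge1$, form a stratum $\mathcal H(\kappa)$. Its connected components were classified in \cite{KZ03}. Each of them carries a Masur--Veech measure, to which the words ``almost every'' refer.

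Almost every translation flow is uniquely ergodic, by H.~Masur \cite{Ma82} and W.~Veech \cite{Ve82}. The deviation of its ergodic averages is governed by the Kontsevich--Zorich exponents $1=\lambda_1>\lambda_2\ge\dots\ge\lambda_g$, by A.~Zorich \cite{Zo97} and G.~Forni \cite{F02}. For $g\ge2$ it is weakly mixing, by A.~Avila and Forni \cite{AF07}; see \cite{ACF} for individual surfaces.

Effective weak mixing is expressed by bounds on twisted ergodic integrals. Power savings were first obtained in genus two by A.~Bufetov and B.~Solomyak \cite{BS18}, and then in every genus by Forni. We write $|f|_1$ for the norm in the Sobolev space $H^1(M)$, and we consider only orbit segments which avoid the zeros of $h$.

\begin{theorem}[\cite{F22}]\label{thm:F}
Let $g\ge2$. There are $\alpha_\kappa,\beta_\kappa,N_\kappa>0$ such that, for almost every $h\in\mathcal H(\kappa)$, all $\lambda\ne0$ and all $f\in H^1(M)$ of zero average,
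$$
\Big|\int_0^{\cT}e^{2\pi i\lambda t}f(\phi_tx)\,dt\Big|\le C(h)\,\frac{(1+\lambda^2)^{N_\kappa/2}}{|\lambda|^{\beta_\kappa}}\,|f|_1\,\cT^{1-\alpha_\kappa}.
$$
\end{theorem}

A bound uniform in $\lambda$, for smoother functions and with another exponent, is also stated in \cite{F22}. A symbolic approach to the H\"older regularity of the spectrum in every genus is given in \cite{BS21}, and interval exchanges are treated in \cite{AFS}. In these works the saving is an unspecified positive number depending on the stratum. We show that in large genus it can be taken arbitrarily close to the largest possible value.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $g_0$ with the following property. Let $\mathcal C$ be a non-hyperelliptic component of any stratum of genus $g\ge g_0$. For almost every $h\in\mathcal C$ there is $C(h)$ such that, for all $f\in H^1(M)$ of zero average, all $x\in M$ and all $\cT\ge1$,
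\begin{equation}\label{eq:main}
\sup_{\lambda\in\R}\Big|\int_0^{\cT}e^{2\pi i\lambda t}f(\phi_tx)\,dt\Big|\le C(h)\,|f|_1\,\cT^{\frac12+\eps}.
\end{equation}
\end{theorem}

For any component $\mathcal C$, let $\alpha(\mathcal C)$ be the supremum of the numbers $\alpha$ for which \eqref{eq:main} holds almost everywhere with $\cT^{1-\alpha}$ on the right.

\begin{corollary}\label{cor:sharp}
Every component satisfies $\alpha(\mathcal C)\le1/2$. As $g\to\infty$, $\alpha(\mathcal C)\to1/2$ uniformly over the non-hyperelliptic components, and $\alpha(\mathcal C)\to0$ along the hyperelliptic ones.
\end{corollary}

\begin{corollary}\label{cor:spec}
Let $h$ satisfy \eqref{eq:main}, let $f\in H^1(M)$ have zero average and spectral measure $\sigma_f$, and let $f'\in L^2(M)$. For all $\lambda\in\R$, $0<r\le1$ and $\cT\ge1$,
$$
\sigma_f([\lambda-r,\lambda+r])\le C|f|_1^2\,r^{1-2\eps},\qquad
\frac1{\cT}\int_0^{\cT}|\langle f\circ\phi_t,f'\rangle|^2dt\le C|f|_1^2\|f'\|_{L^2}^2\,\cT^{-1+2\eps}.
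$$
If $s>1/2$, $\lambda\ne0$ and $G\in H^s(\T,H^1(M))$ has zero average, then
$$
\Big|\int_0^{\cT}G(\phi_tx,y+\lambda t)\,dt\Big|\le C_s\|G\|\,(\cT^{1/2+\eps}+|\lambda|^{-1}).
$$
\end{corollary}

\begin{remark}
The value $1/2$ is also the large genus limit of $\lambda_2$ predicted in \cite{KZ97}. That prediction concerns the single frequency $\lambda=0$, whereas \eqref{eq:main} controls all frequencies at once. We give no rate of convergence in Corollary~\ref{cor:sharp}, and we do not determine $\alpha(\mathcal C)$ for a fixed component.
\end{remark}

The proof uses the randomness which is available in a single renormalization step when the genus is large. In section~\ref{sec:zip} we set up an induction in which the lengths of the exchanged intervals are essentially independent, given the past. In section~\ref{sec:model} we show that its permutations behave like uniformly random ones. In section~\ref{sec:corr} we deduce that twisted correlations are small unless the twist is close to a coboundary; such twists are called resonant. Section~\ref{sec:cocycle} turns this into a bound for high moments of the twisted cocycle, strong enough for a union bound over frequencies. In section~\ref{sec:res} we prove that every frequency is resonant only for a small fraction of the time. This takes the place of the linear elimination argument of \cite{AF07,F22}. Theorem~\ref{thm:main} is proved in section~\ref{sec:proof}, and the corollaries in section~\ref{sec:spec}.

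\section{Zippered Rectangles}\label{sec:zip}

\noindent{\bf Notation.} Let $d=2g+\nu-1\in[2g,4g]$ and $e(x)=e^{2\pi ix}$. Asymptotic statements refer to $g\to\infty$ and are uniform in $\kappa$. We write $A\la B$ for $A\le d^{o(1)}B$. An event is \emph{likely} if its probability is $1-o(1)$, and \emph{negligible} if its probability is smaller than every power of $d^{-1}$.

\smallskip
Let $\mathcal X$ be the space of pairs $x=(h,o)$, where $h$ has type $\kappa$ and any area, and $o\in M$. Let $\mu$ be the probability measure $Z^{-1}e^{-\operatorname{area}(h)}dh\,do$, where $dh$ is Lebesgue measure in period coordinates. It is invariant under the Teichm\"uller flow $g_t$, which contracts the vertical by $e^{-t}$.

We use the volume asymptotics of A.~Aggarwal \cite[Theorem 1.4]{Ag20} (see also \cite[Theorem 1.5]{CMSZ}): with labelled zeros, $2d\operatorname{Leb}\{\operatorname{area}\le1\}\sim4/\prod(k_i+1)$. Our zeros are unlabelled, so
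\begin{equation}\label{eq:Z}
Z=d\cdot d!\,\operatorname{Leb}\{\operatorname{area}\le1\}\sim 2\,d!/z_\kappa,\qquad z_\kappa:=|\operatorname{Aut}\kappa|\prod(k_i+1).
\end{equation}
The two spin parities have asymptotically equal volumes \cite[Theorem 1.6]{CMSZ}, and hyperelliptic volumes are factorially small \cite{AEZ}. Hence every non-hyperelliptic component has measure at least $1/3$ in large genus, and likely events remain likely on it.

For $L>0$ let $I=I_L(x)$ be the maximal open horizontal segment through $o$ from which all upward trajectories of length $L$ avoid the zeros. These segments decrease as $L$ increases. For fixed $h$ and $L$ they partition $M$ up to a null set. Almost surely the first return map $F$ to $I$ exchanges $d$ intervals $I_a$, with lengths $\ell_a$ and return times (\emph{heights}) $q_a$. The \emph{tower} of the letter $a$ is the rectangle of height $q_a$ over $I_a$.

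Let $t(a),b(a)\in\{1,\dots,d\}$ be the ranks of $I_a$ and of $FI_a$ in $I$, and put $\pi=(t,b)$. Let $\alpha_0,\alpha$ be the first and last letters in the \emph{top} order $t$, and $\beta_0,\beta$ those in the \emph{bottom} order $b$. The directed graph $G_\pi$ has a top edge from each $a\ne\alpha$ to its top successor $a^+$, and a bottom edge from each $a\ne\beta$ to its bottom successor $a_+$.

To a top edge $e$ attach the height $y_e$ of the zero above the common endpoint of $I_a$ and $I_{a^+}$. To a bottom edge attach the depth $y_e$ of the zero below the common endpoint of $FI_a$ and $FI_{a_+}$. Let $u_-,u_+$ be the heights of the zeros above the two ends of $I$. Measuring both sides of a tower gives
\begin{equation}\label{eq:cons}
q_a=\sum_{e\text{ into }a}y_e+u_-(1_{a=\alpha_0}-1_{a=\beta_0})=\sum_{e\text{ out of }a}y_e+u_+(1_{a=\alpha}-1_{a=\beta}).
\end{equation}
We call $(\pi,y,u_\pm)$ the \emph{state} at level $L$. As in Veech's construction \cite{Ve82}, the only constraints on these data are \eqref{eq:cons}, $0<u_\pm<L$, $y_e>L$ on top edges, $y_e>0$ on bottom edges, and $\ell_a>0$. Together with the position of $o$ in $I$ they form period coordinates on $\mathcal X$, and the area is $\sum\ell_aq_a$. Thus $\mu$ projects to
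\begin{equation}\label{eq:mu}
Z^{-1}|I|\,e^{-\sum\ell_aq_a}\,d\ell\,dy\,du_-\,du_+ ,
\end{equation}
where $dy$ is normalized by the lattice of integer circulations on $G_\pi$.

\begin{lemma}\label{lem:markov}
The $\sigma$-algebras $\cF_L$ generated by the states increase with $L$. For $L'<L$, the itineraries of the towers of level $L$ through those of level $L'$ are $\cF_L$-measurable. Given $\cF_L$, the law of $\ell$ is that of independent exponential variables with means $\bl_a:=1/q_a$, weighted by $|I|/\sum\bl_a$.
\end{lemma}

\begin{proof}
The horizontal leaf containing $I_L$ crosses the towers at heights which depend only on the state. No zero lies within distance $L$ above $I_L$. Hence the ends of $I_{L'}$ are the first points where this leaf meets the side of a tower less than $L'$ below a zero. These points, the first intersections of the vertical separatrices with $I_{L'}$, and their order along the leaf can all be read from the state. The last assertion is \eqref{eq:mu}.
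\end{proof}

From now on, the state of $x$ means its state at level $L=1/d$.

\section{The Masur--Veech Measure in Large Genus}\label{sec:model}

Put $\theta=10^{-6}$, $D=d^{1-10\theta}$ and $\rho(a)=\min(t(a),d+1-t(a))$. A top or bottom \emph{interval} is a set of letters consecutive in that order. A letter $a$ is
\begin{itemize}
\item \emph{wide} if $\bl_a\ge d^{1/2-20\theta}$;
\item \emph{clear} if $|b(a)-t(a')|\ge d^{1-300\theta}$ for every wide letter $a'$;
\item \emph{regular} if it is clear and $b(a)$ is at distance at least $D$ from $0$, $d$ and $t(a)$.
\end{itemize}

\begin{definition}
A state is \emph{good} if the following properties hold, together with those obtained by exchanging top and bottom. Here $J$ is any top interval and $J'$ any bottom interval.
\begin{enumerate}
\item[(G1)] $1\la\bl_a\la\rho(a)^{1/2}$ for all $a$.
\item[(G2)] $\#\{a\in J:\bl_a\ge x\}\la1+|J|x^{-2}$ for all $x\ge1$.
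\item[(G3)] $\big||J\cap J'|-|J||J'|/d\big|\la|J|^{1/2}+|J|d^{-1/8}$.
\item[(G4)] $\sum_{a\in J}\bl_a=\bar c|J|+O(d^{0.998})$, where $\bar c:=d^{-1}\sum\bl_a=d^{o(1)}$.
\item[(G5)] Irregular letters have $\bl_a\le d^{-\theta}\rho(a)^{1/2}$. Letters with $\rho(a)\le d^{210\theta}$ are clear.
\item[(G6)] If $\sum u_a=0$, then $\sum|u_a|^2\la\sum|u_{a^+}-u_a|^2+\sum|u_{a_+}-u_a|^2$.
\item[(G7)] At most $d^{0.4}$ edges have $y_e\le d^{-0.7}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:good}
For a suitable choice of the implicit factors, a good state is $\mu$-likely.
\end{theorem}

We first verify these properties in an explicit random model. We then show that the states so obtained account for asymptotically all of the volume \eqref{eq:Z}. The counting of coincidences below goes back to \cite{BrSh}; see \cite{BCS} for directed graphs. The final computation is analogous to small subgraph conditioning \cite{RW}.

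\subsection{The model}
Add a letter $0$ and close the two orders through $0$ into cycles $c_t,c_b$ of length $d+1$. Put $\sigma=c_t^{-1}c_b$. The cycles of $\sigma$ correspond to the zeros, and a cycle with $k+1$ elements outside $\{0,\alpha\}$ gives a zero of order $k$. Let $\mathcal P$ be the set of all $\pi$, up to relabelling and not necessarily irreducible, for which this rule gives the type $\kappa$.

Choose $\pi\in\mathcal P$ uniformly, and choose independent uniform variables $p_a\in[0,1]$ for $a\ne\alpha,\beta$. Let $P$ be the Markov chain on $G_\pi$ which leaves $a$ by the top edge with probability $p_a$. It leaves $\alpha$ and $\beta$ by their only edges. The model is symmetric in top and bottom.

To study it we label the letters, fix $\sigma$ and $\alpha$, and uncover the values of $c_t$ or $c_t^{-1}$ as they are needed. The value $c_t(\alpha)=0$ is known from the start. The out-neighbours of $a$ are $c_ta$ and $c_t\sigma a$. Its in-neighbours are $c_t^{-1}a$ and $\sigma^{-1}c_t^{-1}a$.

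\begin{lemma}\label{lem:explore}
We have $\#\mathcal P\sim Z$. After $r=o(d)$ values have been uncovered, the next one equals any given letter with probability $(1+O(r/d))/d$. The only exceptions are the values already taken and at most two letters which would close a short cycle of $c_t$ or $c_b$.
\end{lemma}

\begin{proof}
By Boccara's formula \cite{Bo80}, a permutation of $n$ points with cycle lengths $n_i$ is a product of two $n$-cycles in $(n-1)!\int_0^1\prod_i(x^{n_i}-(x-1)^{n_i})\,dx$ ways. A fixed point contributes the factor $1$. Every other factor is at most $(x^2+(1-x)^2)^{n_i/2}$ in modulus, and equals $x^{n_i}(1+O((1-x)^2))$ near $x=1$. So for an even permutation with $f=o(n)$ fixed points the number of ways is $2(n-2)!\,(1+O((f+1)/n))$.

Prescribing $c_t(a)=v$ amounts to deleting $v$ from both cycles. This replaces $\sigma$ by $(a\ v)\,\sigma\,(\sigma^{-1}a\ \ v)$, which is even and has at most four new fixed points. Hence $r$ compatible prescriptions have $2(d-1-r)!\,(1+O(r/d))$ completions. This gives the second assertion. For the first, there are $d$ choices of $\alpha$, then $(1+o(1))d^2(d-1)!/z_\kappa$ choices of $\sigma$, then $(2+o(1))(d-2)!$ choices of $c_t$, and each $\pi$ has $d!$ labellings.
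\end{proof}

A \emph{draw} is a newly uncovered value or a uniformly chosen starting letter. It is a \emph{coincidence} if it equals $\sigma^ia$, $|i|\le2$, where $a$ is $0$, $\alpha$, a letter fixed in advance, or an earlier draw. Without coincidences the explored graph is a forest. Among $r=o(d)$ draws there are $m$ or more coincidences with probability at most $(Cr^2/d)^m$.

Let $k_0=\lceil\log^2d\rceil$ and $k=k_0^2$. Let $Q^{(j)}=(1,\dots,1)P^j$, and let $\mathsf J$ be the matrix with all entries $1/d$.

\begin{lemma}\label{lem:walk}
For every letter $v$ and every $j\le k$,
\begin{equation}\label{eq:local}
\E\,(Q^{(k)}_v-Q_v^{(j)})^2\le(2/3)^j+d^{-1/2}.
\end{equation}
Moreover it is likely that
\begin{equation}\label{eq:mix}
\|(1-\mathsf J)P^{k_0}\|\le1/2\qquad\text{and}\qquad\max_{v,\ j\le k}Q_v^{(j)}\la1 .
\end{equation}
\end{lemma}

\begin{proof}
We run walks one after another in the same random environment. Two walks leave a letter by the same edge with probability $\E(p^2+(1-p)^2)=2/3$.

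Let $j\le i\le k$. Then $d^{-2}\E Q_v^{(i)}Q_v^{(j)}$ is the probability that two walks of lengths $i$ and $j$, with uniform starting letters, both end at $v$. This requires two coincidences, and three have probability $O(k^6d^{-3})$. With exactly two, there are two possibilities for the second walk. It starts on the first, $j$ steps before the end, and follows it. Or it joins the first through the other in-neighbour, $l<j$ steps before the end, and follows it from there. Hence
\begin{equation}\label{eq:two}
\E Q_v^{(i)}Q_v^{(j)}=(\tfrac23)^j+\sum_{l<j}\tfrac12(\tfrac23)^l+O(k^6/d)=\tfrac32-\tfrac12(\tfrac23)^j+O(k^6/d).
\end{equation}
This gives \eqref{eq:local}.

Next, $d^{-1}\E\|P^{k_0}\|_{HS}^2$ is the probability that two walks of length $k_0$ from the same uniform letter have the same end. Two coincidences contribute $o(1/d)$. With one coincidence, the explored graph is at worst a rooted tree with two vertices identified. Distinct paths of equal length can then have the same end only if these two vertices have equal depth. As above, this contributes at most $(3/2+o(1))/d$.

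It remains to consider identical paths. If the first walk visits $m$ distinct letters, the second copies it with conditional probability at most $C(2/3)^m$. For $m\le k_0$, the first walk does so with exactly one coincidence with probability at most $Cm^2/d$. For fixed $m$ this probability is $o(1/d)$, because the walk must then go round a cycle an unbounded number of times. By dominated convergence, identical paths contribute $o(1/d)$. With \eqref{eq:two} we get
$$
\E\|(1-\mathsf J)P^{k_0}\|^2_{HS}=\E\|P^{k_0}\|_{HS}^2-d^{-1}\E\|Q^{(k_0)}\|^2=o(1).
$$
Finally, $m$ walks with a common end require $m-1$ coincidences. So $\E\sum_v(Q_v^{(j)})^m\le C_m d\,k^{2m}$ for every $m$, which gives the last bound.
\end{proof}

When \eqref{eq:mix} holds, $\|(1-\mathsf J)P^{jk_0}\|\le2^{-j}$ for all $j$. Then $P$ has a unique stationary vector $\hat q$ with $\sum\hat q_a=d$, and $\hat q=Q^{(k)}+O(d^{-10})$.

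Given $r$, let $Y_a$ be the product of the transition probabilities along the $r$ top edges preceding $a$, and let $Y_a'$ be the same for bottom edges. If $\min(t(a),b(a))\le r$, put $Y_a=Y_a'=1$.

\begin{lemma}\label{lem:lower}
For every $\eta>0$ there is $r$ such that it is likely that $\hat q_a\ge d^{-\eta}\max(Y_a,Y'_a)$ for all $a$.
\end{lemma}

\begin{proof}
Choose $j$ with $m:=2^j\in[k^5,2k^5]$. Suppose that $O(m)$ values have been uncovered, and that $U$ is a set of $m$ letters whose in-neighbours are still unknown. We claim that $\sum_UQ_u^{(k)}\ge m/10$ outside a negligible event.

Run $\lfloor d/\sqrt m\rfloor$ walks of length $k$ from uniform letters. Outside a negligible event their draws use up only $O(k\sqrt m)=o(m)$ letters of $U$. Each walk, given the previous ones, has no coincidence before its last step with probability $1-o(1)$. It therefore ends in $U$ with probability at least $(1-o(1))m/d$. So at least $\sqrt m/2$ walks end in $U$, outside a negligible event. In an environment which violates the claim this has probability at most $1/5$, by Markov's inequality. The claim follows.

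Now fix $a$ and uncover its $r$ top predecessors, assuming they exist. From the bottom in-neighbour of each of them explore the backward tree of depth $j$, abandoning a tree at any coincidence. With probability $1-o(1/d)$ there is at most one coincidence. We then obtain $r-3$ disjoint binary trees with independent weights. In each tree, the probability that some path from a leaf to the corresponding predecessor has weight less than $d^{-\eta}$ is at most $2^{2j+1}d^{-\eta/2}$, because $\E p^{-1/2}=2$.

If $r$ is large, then with probability $1-o(1/d)$ some tree has no such path. Apply the claim to its leaves. Under \eqref{eq:mix}, stationarity gives $\hat q\ge d^{-\eta}$ at one of the predecessors, and so $\hat q_a\ge d^{-\eta}Y_a$. The bound with $Y_a'$ is symmetric. For the first $r$ letters of either order a single tree suffices, since there are boundedly many of them.
\end{proof}

On a binary tree with independent uniform weights, the sums $W_j$ of the weights of the paths of length $j$ to the root form a martingale. Its limit satisfies $\E(W-W_j)^2\le(2/3)^j$. It is the unique square integrable solution of mean one of the distributional equation $W=p'W'+p''W''$. So $W$ has density $4xe^{-2x}$, and $\E W^{-1}=2$.

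\begin{lemma}\label{lem:model}
In the model it is likely that {\rm(G1)--(G7)} hold for $q=\hat q$ and the stationary edge flow. Moreover one can take $2|J|+O(d^{0.997})$ in {\rm(G4)}, and the conclusion persists if the thresholds for $\bl_a$ and $y_e$ are changed by factors $d^{o(1)}$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be arbitrarily small and put $\tilde\ell_a=d^\eta/\max(Y_a,Y_a')$. By Lemma~\ref{lem:lower} we may assume $\bl_a\le\tilde\ell_a$. A bounded product of transition probabilities of distinct edges has bounded moments of every order greater than $-1$. Call two letters \emph{distant} if their ranks differ by more than $r$ in both orders. For pairwise distant $a_1,\dots,a_m$ and $1\le x_i\le d$ we obtain
\begin{equation}\label{eq:tail}
\PP(\tilde\ell_{a_i}\ge x_i\text{ for all }i\mid\pi)\le C\,d^{4\eta m}\prod x_i^{-2}.
\end{equation}

\emph{(G1), (G2), (G7).} The case $m=1$ and \eqref{eq:mix} give (G1). By counting distant $m$-tuples, the number in (G2) exceeds $d^{5\eta}(1+|J|x^{-2})$ with probability $O(d^{-\eta m})$. A union bound over $J$ and dyadic $x$ gives (G2). The flow through an edge leaving $a$ is at least $d^{-\eta}Y_a$ times the transition probability of that edge. A first moment bound gives (G7).

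\emph{(G3).} It suffices to treat $|J|=r_1\le d^{1/4}$, with error $\la r_1^{1/2}$ outside a negligible event. For fixed $\sigma$, the cycle $c_b$ is uniform conditioned on an event of probability of order $d^{-2}$. We may therefore drop the conditioning. Write $c_b(a)=\varphi^{-1}(\varphi(a)+1)$, where $\varphi$ is a uniform bijection onto $\Z/(d+1)$.

A top step from $a$ first uncovers the position $\varphi(\sigma^{-1}a)$, and then the letter in the next position. Follow $r_1$ steps, stopping if the path closes. The letter sought can be known already only if two freshly uncovered positions lie within $r_1+1$ of each other. The position sought can be known already only if the letter $a$ was, or if the fresh letter $a$ is the $\sigma$-image of an earlier one. So the number of steps which are not fresh is bounded by a constant times the number of occurrences of events of conditional probability $O(r_1^2/d)$. Outside a negligible event this number is $O(\log^2d)$. Fresh positions are uniform among $d-O(r_1)$ values, and Azuma's inequality gives the bound.

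\emph{(G4).} Take $2^j\asymp d^{1/20}$ and $x=d^{0.004}$. By (G1), (G2) and \eqref{eq:local}, it is likely that replacing every $1/\hat q_a$ by $\psi_a=\min(1/Q_a^{(j)},x)$ causes a total error $\la d/x+dx^2(2/3)^{j/2}$. Explore the backward trees of depth $j$ of $\lfloor d^{1/10}\rfloor$ consecutive letters ending at a uniform letter. There is no coincidence with probability $1-O(d^{-0.6})$. The $\psi_a$ can thus be coupled with a $(j+1)$-dependent sequence of mean $\E\min(1/W_j,x)=2+O(1/x)$. Their average differs from $2$ by $O(1/x)$ in $L^1$. Averaging over the last letter gives (G4) for all $J$ at once.

\emph{(G5).} Uncover the first and last $d^{5\theta}$ top letters, and then the first and last $2D$ bottom letters. The two sets meet with probability $O(d^{5\theta}D/d)=o(1)$. In each dyadic range of $\rho\ge d^{5\theta}$, (G3) shows that a proportion $\la d^{-5\theta/2}$ of the letters have $b(a)$ within $D$ of $0$, $d$ or $t(a)$. By \eqref{eq:tail} it is likely that none of these has $\tilde\ell_a>d^{-\theta}\rho(a)^{1/2}$.

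Now let $S$ be the set of letters with $\rho(a)\le d^{210\theta}$ or $\tilde\ell_a>d^{-\theta}\rho(a)^{1/2}$. We count pairs $(a,a')$ with $a\in S$, $a'$ wide and $|b(a)-t(a')|<d^{1-300\theta}$. The expected number of distant pairs is $d^{(210+40-300)\theta+O(\eta)}$. In a pair which is not distant, one of the letters has $|b-t|\le d^{1-300\theta}+r$. By (G3) there are $\la d^{1-300\theta}$ such letters, so these pairs contribute $d^{(40-300)\theta+O(\eta)}$. Hence it is likely that all letters of $S$ are clear.

\emph{(G6).} By \eqref{eq:mix} and Schur's test, $\|P^j\|\la1$ for $j\le k_0$. If $\mathsf Ju=0$, then $\|u\|\le2\|u-P^{k_0}u\|\la\|u-Pu\|$.
\end{proof}

\subsection{Comparison with the Masur--Veech measure}
Let $\det'$ be the product of the non-zero eigenvalues of $1-P$.

\begin{lemma}\label{lem:weight}
If $\mathcal E$ is a likely event on which \eqref{eq:mix} holds and $\hat q>0$, then
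$$
\E\Big[\frac{1_{\mathcal E}}{2\hat q_\alpha\hat q_\beta\det'}\Big]\ge1-o(1).
$$
\end{lemma}

\begin{proof}
On $\mathcal E$ we have $-\log\det'=\sum_{m\le k}(\operatorname{tr}P^m-1)/m+o(1)$. For a simple directed cycle $\omega$, let $p_\omega$ be the product of its transition probabilities. We keep only closed paths which are powers of simple cycles. For fixed $m_0$ this gives, up to an error tending to zero in probability,
\begin{equation}\label{eq:det}
-\log{\det}'\ge\sum_{m\le m_0}\Big(\sum_{|\omega|=m}\log\frac1{1-p_\omega}-\frac1m\Big)+\sum_{m_0<m\le k}\Big(\sum_{|\omega|=m}p_\omega-\frac1m\Big).
\end{equation}
A cycle of length $m$ can follow any of the $2^m-2$ non-constant words in top and bottom. By Lemma~\ref{lem:explore}, $\E\sum_{|\omega|=m}p_\omega=(1-2^{1-m})/m+O(k^4/d)$. Two walks from uniform letters which trace distinct intersecting cycles require three coincidences. So the last sum in \eqref{eq:det} has variance at most $\sum_{m>m_0}(2/3)^m+o(1)$. It tends to zero in probability when $d\to\infty$ and then $m_0\to\infty$.

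By Lemma~\ref{lem:explore} and factorial moments, the numbers of cycles of lengths $m\le m_0$ converge to independent Poisson variables with means $(2^m-2)/m$. This remains true after conditioning on the backward trees of fixed depth at $\alpha$ and $\beta$. It is likely that all these cycles and trees are disjoint. By \eqref{eq:local}, $\hat q_\alpha$ and $\hat q_\beta$ converge to independent copies of $W$, independent of the cycles.

For a product $p_\omega$ of $m\ge2$ uniform variables, $\E(1-p_\omega)^{-1}=\sum_{n\ge1}n^{-m}$. So the exponential of the first sum in \eqref{eq:det} has a limit law whose mean tends, as $m_0\to\infty$, to
$$
\exp\sum_{m\ge1}\frac1m\Big(\sum_{n\ge2}\frac{2^m-2}{n^{m}}-1\Big)=\frac14\prod_{n\ge3}\frac{(n-1)^2}{n(n-2)}=\frac12 .
$$
Divided by their means, these limit variables form a martingale in $m_0$. It is uniformly integrable, because the product of the factors with $m\ge3$ is bounded in $L^2$. Fatou's lemma now gives the lower bound $\frac12\cdot(\E W^{-1})^2\cdot\frac12=1$.
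\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Let $\mathcal E$ be the event that the conclusions of Lemmas~\ref{lem:walk}--\ref{lem:model} hold. On $\mathcal E$ all entries of $P^k$ are positive. Given $u_\pm\in(0,1/d)$, we construct a particular solution $y^*$ of \eqref{eq:cons} depending only on $\pi$ and $u_\pm$. Put $1/d$ on every top edge, and route a total flow $1/d$ from $\{\alpha,\beta\}$ to $\{\alpha_0,\beta_0\}$ along shortest directed paths. The corresponding heights lie in $[0,2/d]$, and all but $O(k)$ of them are at most $1/d$.

For $s\in[1/\log d,\log d]$, add to $y^*$ the stationary edge flow of $P$ multiplied by $s$. By Lemma~\ref{lem:model} the resulting state is good. Distinct parameters give distinct states.

We compute the Jacobian as in the theory of Dirichlet environments \cite{Sa11}. At each letter $a\ne\alpha,\beta$ replace the two outgoing flows by their sum $q_a^0$ and the proportion $p_a$. Then impose conservation at every letter except $\beta$. This gives
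$$
dy=\prod_{a\ne\alpha,\beta}q_a^0\ \frac{dq^0_\beta\,dp}{\det(1-P)^{(\beta)}},
$$
where $(\beta)$ denotes deletion of a row and a column. Here $q^0=s\hat q$ and $\det(1-P)^{(\beta)}=\hat q_\beta\det'/d$. Integration over $\ell$ in \eqref{eq:mu} gives the weight
$$
\frac{\sum_a q_a^{-1}}{\prod_a q_a}\ge(1-o(1))\,\frac{2d}s\,e^{-2/s}\prod_a(s\hat q_a)^{-1},
$$
by the precise form of (G4). Integration over $u_\pm$ gives the factor $d^{-2}$. Hence
$$
\mu(\text{good})\ge(1-o(1))\,\frac{\#\mathcal P}Z\int_0^\infty\frac{2e^{-2/s}}{s^3}\,ds\ \ \E\Big[\frac{1_{\mathcal E}}{\hat q_\alpha\hat q_\beta\det'}\Big].
$$
The integral equals $1/2$. Lemmas~\ref{lem:explore} and~\ref{lem:weight} complete the proof.
\end{proof}

\section{Twisted Correlations}\label{sec:corr}

In this section a good state is fixed, and the variables $E_a=q_a\ell_a$ are independent standard exponentials. Let $\Omega$ be the event that, for every intersection $S$ of a top and a bottom interval and every $x>0$,
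$$
\Big|\sum_S(\ell_a-\bl_a)\Big|\le\Big(\sum_S\bl_a^{\,2}\Big)^{\frac12}\log^2d,\quad
\Big|\sum_S(E_a-1)\Big|\le|S|^{\frac12}\log^2d,\quad
\#\{a\in S:E_a\le x\}\le4x|S|+\log^2d .
$$
Its complement is negligible by Bernstein's inequality. On $\Omega$ the following hold.
\begin{itemize}
\item $\ell_a\la\bl_a$ for all $a$.
\item A segment of length $l$ meets $\la1+l$ of the intervals $I_a$, and $\la1+l$ of the $FI_a$.
\item $I_a$ and $FI_a$ lie within $O(d^{0.998})$ of $\bar c\,t(a)$ and $\bar c\,b(a)$ respectively.
\end{itemize}

By (G2) and a dyadic decomposition, every subset $S$ of an interval $J$ satisfies
\begin{equation}\label{eq:subset}
\sum_S\bl_a\la\max_S\bl_a+(|S||J|)^{1/2}.
\end{equation}
There are $\la d^{40\theta}$ wide letters. Let $J$ be a top interval with $|J|\le D$ which either has $|J|\ge d^{100\theta}$ or lies in $\{\rho\le d^{210\theta}\}$. By (G3) and (G5),
\begin{equation}\label{eq:irr}
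\#\{a\in J:a\text{ is irregular}\}\la d^{-10\theta}|J|+|J|^{1/2}.
\end{equation}

\begin{lemma}\label{lem:start}
For every letter $a$, the expected length of the part of $FI_a$ which lies in intervals $I_{a'}$ with $a'$ irregular is at most $d^{-\theta/6}\bl_a$.
\end{lemma}

\begin{proof}
By left-right symmetry assume $i:=b(a)\le(d+1)/2$. On $\Omega$, a partial sum of $\la i$ initial lengths in either order has mean $\la i$ and deviates from it by $\la\sqrt i$, by (G1) and (G2). So $FI_a$ meets only letters of a deterministic top interval $J$ with $\sqrt i\le|J|\la\sqrt i$, on which $t\la i$. Irregular letters have $\rho\ga d^{2\theta}$ by (G1) and (G5). We may therefore assume $i\ge d^{3\theta/2}$.

The offset between $FI_a$ and $I_{a'}$ is $\sum_{b(c)<i}\ell_c-\sum_{t(c)<t(a')}\ell_c$. At least $i/5$ terms survive cancellation. This is clear if $t(a')\ge3i/2$, and follows from (G3) otherwise. By Fourier inversion the offset has density $\la i^{-1/2}$, given $\ell_a$ and $\ell_{a'}$. Hence $\E|FI_a\cap I_{a'}|\la i^{-1/2}\bl_a\bl_{a'}$. Summing over irregular $a'\in J$ with (G5), \eqref{eq:subset} and \eqref{eq:irr} gives $\la(d^{-\theta}+i^{-1/8})\bl_a$.
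\end{proof}

Put $w=d^{1/2-15\theta}$ and $\varsigma=d^{-\theta/7}$. A \emph{kicked orbit} is a sequence $x_j=Fx_{j-1}+\vartheta_j$, where the $\vartheta_j$ are independent and uniform in $[-w,w]$. It is killed if a kick takes it out of $I$ or into the interval of a wide letter.

For a word $\mathbf a=(a_0,\dots,a_n)$, let $m(\mathbf a)$ be the length of the set of points with $F$-itinerary $\mathbf a$. Let $\tilde m(\mathbf a)$ be the analogous quantity for kicked orbits, averaged over the kicks and multiplied by $1_\Omega$. The next lemma says that the kicks cannot be detected once the lengths are averaged out.

\begin{lemma}\label{lem:kick}
Let $1\le n\le d^\theta$.

{\rm(a)} Let $a_0,a_0'$ be regular letters with $|b(a_0)-b(a_0')|\ge D$. Summing over the words which start with them,
$$
\sum_{\mathbf a}|\E m(\mathbf a)-\E\tilde m(\mathbf a)|\le\varsigma\bl_{a_0},\qquad
\sum_{\mathbf a,\mathbf a'}|\E m(\mathbf a)m(\mathbf a')-\E\tilde m(\mathbf a)\tilde m(\mathbf a')|\le\varsigma\bl_{a_0}\bl_{a'_0}.
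$$

{\rm(b)} Let $a_0$ be any letter. The sum of $\E m(\mathbf a)$ over the words with $a_n$ irregular is at most $\varsigma\bl_{a_0}$. If $n\ge2$, the sum over the words with $\bl_{a_n}\ge x$ is $\la(x^{-1}+\varsigma)\bl_{a_0}$. The latter bound also holds for $F^{-1}$.
\end{lemma}

\begin{proof}
Call a word, or a pair of words, \emph{separated} if all its letters are regular and their bottom ranks are at least $D/2$ apart.

On $\Omega$, a kick from a regular letter lands uniformly in a segment of $I$ of length $2w$. This segment meets $\la w$ letters, none of them wide. By \eqref{eq:irr} and (G3), $\la nd^{-10\theta}w$ of them are irregular or have bottom rank within $D$ of an earlier letter. By \eqref{eq:subset} the kick lands in one of these with probability $\la d^{-9\theta/2}$. So kicked orbits, and pairs of them, are separated with probability at least $1-d^{-3\theta}$.

Fix a separated word and the values of the kicks. The length of the set of points with this kicked itinerary depends only on the $\ell_{a_j}$ and on the numbers $L_j+\vartheta_j$, where
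$$
L_j=\sum_{b(c)<b(a_{j-1})}\ell_c-\sum_{t(c)<t(a_j)}\ell_c .
$$
Choose a top interval of $\lfloor D\rfloor$ letters which contains no letter of the word. Let $S_j^-$ and $S_j^+$ be its intersections with the bottom intervals of $\lfloor D/5\rfloor$ letters just before and just after $a_{j-1}$. These sets are disjoint, and by (G3) their size is of order $d^{1-20\theta}$.

Rescale the lengths in each of these sets, so that the total length of $S_j^-$ increases by $\vartheta_j$ and that of $S_j^+$ decreases by $\vartheta_j$. This adds $\vartheta_j$ to $L_j$ for every $j$ and fixes the $\ell_{a_j}$. It therefore turns the kicked itinerary into a true one.

Given the ratios of the lengths in one of the sets $S$, its total length $l$ has a Gamma law. Translating $l$ by $\vartheta$ changes the logarithm of the density by
$$
\frac\vartheta l\Big(|S|-1-\sum_SE_a\Big)+O\Big(\frac{|S|\vartheta^2}{l^2}\Big).
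$$
On $\Omega$ this is $\la w|S|^{-1/2}\la d^{-5\theta}$ in modulus. Hence $\E\tilde m(\mathbf a)\le(1+d^{-3\theta})\E m(\mathbf a)$ for separated words. The same argument applies to separated pairs. The true total mass is $\bl_{a_0}$, respectively $\bl_{a_0}\bl_{a_0'}$, and the kicked total mass is no larger. The one-sided inequality thus implies (a).

For (b) we leave the first step unkicked. By Lemma~\ref{lem:start} we may assume that $a_1$ is regular. Then $|b(a_1)-b(a_0)|\ge D/2$, since $b(a_0)=t(a_1)+o(D)$ on $\Omega$. The argument above applies to the remaining steps and leaves $L_1$ unchanged. By (G2) and \eqref{eq:subset}, a kick from a regular letter lands in a letter with $\bl\ge x$ with probability $\la x^{-1}+d^{-5\theta}$. This proves (b) for $F$. Exchanging top and bottom gives the statement for $F^{-1}$.
\end{proof}

For $\xi\in\T^d$ define the unitary operator $U$ on $L^2(I)$ by $Uf=e(\xi_a)\,f\circ F$ on $I_a$. Let $Kf(x)=\frac1{2w}\int_{I\cap[x-w,x+w]}f$. Let $\chi$ be the indicator function of the intervals of the non-wide letters, and put $B=\chi UK$. Let $\Pi$ be the orthogonal projection on the constants.

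\begin{definition}
Cut both orders into consecutive blocks of $\lfloor d^{1/10}\rfloor$ letters. The twist $\xi$ is \emph{$\delta$-resonant} if there are $u,v\in\T^d$, constant on top blocks and on bottom blocks respectively, such that $\|\xi_a-u_a+v_a\|_{\T}\le\delta$ for all but $d/\log d$ letters. \emph{Resonant} means $\frac1{100}$-resonant.
\end{definition}

\begin{lemma}\label{lem:gap}
Fix $0<\eta<\theta/5$. Let $\ell\in\Omega$ and $d^{5\eta}\le n\le d^\theta$. If $\xi$ is not resonant, then $\|B^n\|\le d^{-1/10}$. If $\xi=0$, then $\|B^n-\Pi\|\le d^{-1/10}$.
\end{lemma}

\begin{proof}
Put $\delta=d^{-\eta}$. Suppose that $\|G\|=1$ and $\|B^2G\|\ge1-\delta^4$, and let $H=BG$. The spectrum of $K$ lies in $[-1/4,1]$, so $\|f-Kf\|^2\le2(\|f\|^2-\|Kf\|^2)$. It follows that
$$
\|H-KH\|^2+\|KH-UKG\|^2=O(\delta^4).
$$
Let $x_a$ and $x_a'$ be the left ends of $I_a$ and $FI_a$. Put $u_a=KH(x_a)$, $v_a=KG(x_a')$ and
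$$
M_a=\frac1w\int_{|x-x_a|\le2w}|H|^2+\frac1w\int_{|x-x'_a|\le2w}|G|^2 .
$$
For $0\le s\le w$ we have $|KH(x_a+s)|^2\le M_a$ and $|KH(x_a+s)-u_a|^2\le(s/w)M_a$, and similarly for $KG$.

A \emph{window} is the set of letters whose points $x_a$, or whose points $x_a'$, lie in a given segment of length $4w$. For non-negative weights $m_a$, the sum $\sum m_aM_a$ is at most $2/w$ times the largest total weight of a window. In particular
\begin{equation}\label{eq:grad}
\sum|u_{a^+}-u_a|^2+\sum|v_{a_+}-v_a|^2=O(1/w).
\end{equation}

Call $a$ \emph{moderate} if $\delta^2\le\ell_a\le\delta^{-1}$. By (G2) and the definition of $\Omega$, a window contains $\la\delta^2w$ letters which are not moderate. By \eqref{eq:subset}, those among them which are not wide have total length $\la\delta w$. For a moderate letter,
$$
\ell_a|u_a-e(\xi_a)v_a|^2\le3\int_{I_a}|KH-UKG|^2+C\ell_a^2M_a/w .
$$
These bounds and the identity $H=\chi H$ give
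\begin{equation}\label{eq:uv}
\sum_a|u_a-e(\xi_a)v_a|^2\la\delta^2,\qquad\Big\|H-\sum_{a\text{ moderate}}u_a1_{I_a}\Big\|^2\la\delta .
\end{equation}
The second inequality implies $\sum|u_a|^2\ge\delta/2$.

By \eqref{eq:grad} and \eqref{eq:uv}, the function $|u|$ varies little along both kinds of edges. So (G6) gives $\sum(|u_a|-c)^2\la\delta^2$, for some $c$ with $c^2\ge\delta/3d$. By Chebyshev's inequality the following hold for all but $\la\delta d$ letters: $|u_a|\ge c/2$; $|u_a-e(\xi_a)v_a|\le c/1000$; and $u_a$, $v_a$ are within $c/1000$ of their values at the start of the top, respectively bottom, block of $a$. Taking arguments shows that $\xi$ is resonant. Hence $\|B^2\|\le1-\delta^4$ for non-resonant $\xi$, which proves the first assertion.

If $\xi=0$, we apply (G6) to $u$ itself. With \eqref{eq:uv} it shows that $H$ is within $o(1)$ of a constant multiple of the indicator of the moderate intervals. These fill all but a proportion $o(1)$ of $I$, so $\|\Pi H\|\ge1/2$. On the other hand $\|B\Pi-\Pi\|$ and $\|\Pi B-\Pi\|$ are $O(d^{-1/5})$, since the wide letters have total length $\la d^{1/2+40\theta}$. Thus $G$ cannot be orthogonal to the constants. So $B_0=(1-\Pi)B(1-\Pi)$ satisfies $\|B_0^2\|\le1-\delta^4/2$. As $B=\Pi+B_0+O(d^{-1/5})$, the second assertion follows.
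\end{proof}

We identify $z\in\C^d$ with the function equal to $z_a$ on $I_a$, and put $\|z\|_*^2=\sum\bl_a|z_a|^2$.

\begin{theorem}\label{thm:diff}
There is an absolute constant $c\in(0,\theta)$ with the following property. Fix $z$ and $\xi$. Assume that $\xi$ is not resonant, or that $\xi=0$ and $\sum\bl_az_a=0$. Then, with probability at least $1-d^{-c}$,
$$
\Big\|\sum_{j<n}U^jz\Big\|^2_{L^2(I)}\la n\|z\|_*^2\qquad\text{for all }n\le d^c.
$$
\end{theorem}

\begin{proof}
Assume $\|z\|_*=1$. Let $f$ be the restriction of $z$ either to the regular or to the irregular letters. Below, $c_1,c_2,\dots$ are absolute positive constants. We show that, for every fixed small $\eta$,
\begin{equation}\label{eq:cor}
\E|\langle U^nf,f\rangle|\le d^{-c_1}\qquad(2d^{5\eta}\le n\le d^\theta).
\end{equation}
The theorem follows by expanding the square, with the trivial bound for smaller $n$ and Markov's inequality for the sum of the other terms.

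We shall use the Cauchy--Schwarz inequality on sums over words. The total weight $\E m$ or $\E\tilde m$ of the words ending at $a$ is at most $\bl_a$. The total weight of the pairs ending at $(a,a')$ is at most $2\bl_a\bl_{a'}$. For the irregular part, \eqref{eq:cor} then follows from Lemma~\ref{lem:kick}(b).

Let $f$ be the regular part. Split it as $\sum f_i$ along consecutive bottom intervals of $\lceil D\rceil$ letters. Put
$$
X_i=\langle U^nf,f_i\rangle,\qquad\tilde X_i=1_\Omega\langle UKB^{n-1}\chi f,f_i\rangle .
$$
These are the same sum over words, with weights $m$ and $\tilde m$ respectively. Lemma~\ref{lem:kick}(a), applied to the pairs with $|i-i'|\ge2$, gives
\begin{equation}\label{eq:var}
\E\Big|\sum X_i\Big|^2\le\E\Big|\sum\tilde X_i\Big|^2+3\sum\E(|X_i|^2+|\tilde X_i|^2)+2\varsigma^{1/2}.
\end{equation}

For non-resonant $\xi$ the first term on the right is at most $d^{-c_2}$, by Lemma~\ref{lem:gap}. For $\xi=0$ we must also bound $\Pi\chi f$. The irregular and the wide letters have total mean length $\la d^{1-5\theta}$, by \eqref{eq:subset} and \eqref{eq:irr}. So $\int\chi f$ has squared mean $\la d^{1-5\theta}$, and its variance is $\la d^{1/2}$. Since $|I|\ga d$ on $\Omega$, the same bound holds.

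For the second term replace $f$ by $|f|$ and $\xi$ by $0$, which can only increase $|X_i|$ and $|\tilde X_i|$. On $\Omega$ the support of $f_i$ has length $\la D$. So Lemma~\ref{lem:gap} gives $\tilde X_i\la d^{-5\theta}\|f_i\|_*$. Lemma~\ref{lem:kick}(a) then gives $\E X_i\le d^{-c_3}\|f_i\|_*$, while $X_i\la\|f_i\|_*$ on $\Omega$. Thus the second term of \eqref{eq:var} is at most $d^{-c_4}$. This proves \eqref{eq:cor}.
\end{proof}

\section{The Twisted Cocycle}\label{sec:cocycle}

We return to the measure $\mu$. Fix an integer $m\ge2$, and put $R=d^\tau$ and $\gamma=R^{-m-1}$, where $\tau>0$ is small in terms of $m$. Primes refer to the level $R/d$. We write $\cF=\cF_{1/d}$ and $\cF'=\cF_{R/d}$. For fixed $h$, the segment $I$ is partitioned by the possible segments $I'$, which we call its \emph{children}.

If the tower $a'$ has itinerary $a_0,\dots,a_{r-1}$, put $r(a')=r$ and
$$
(M(\lambda)z)_{a'}=\sum_{i<r}e\big(\lambda(q_{a_0}+\dots+q_{a_{i-1}})\big)z_{a_i}.
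$$
This is the value of $\sum_{i<r}U^iz$ on $I'_{a'}$ for the twist $\xi=\lambda q$. It is the twisted cocycle of \cite{BS21,F22}, written for our induction. Note that $M(0)q=q'$, and that $M(\lambda)$ does not increase $\max_a|z_a|/q_a$.

Put $z'=M(\lambda)z$, with one exception. If $\lambda=0$ and the state is good, we first subtract from $z$ the multiple of $q$ which makes $\sum\bl_az_a=0$. Define
$$
N=\sum_a\Big(\frac1{q_a}+\frac\gamma{q_a^2}\Big)|z_a|^2,\qquad
N'=\sum_{a'}\Big(\frac R{q'_{a'}}+\frac{R^2\gamma}{q_{a'}'^{\,2}}\Big)|z'_{a'}|^2 .
$$
Thus $N'$ is the same quadratic form as $N$, for the renormalized point $g_{\log R}\,x$. By (G1) and (G4) the subtraction multiplies $N$ by $\la1$, so we may ignore it in the proof below. Split $N'=N'_{\le3}+N'_{\ge4}$ according to the value of $r(a')$.

\begin{lemma}\label{lem:step}
Let the state of $x$ be good, and let $z$ be $\cF$-measurable.

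{\rm(a)} If $\ell\in\Omega$, the sum of $N'_{\le3}$ over all children is $\la R^2N$.

{\rm(b)} Assume that $\lambda=0$ or that $\lambda q$ is not resonant. Let $\mathcal E'$ be the event that $g_{\log R}\,x$ has a good state. Then $\E[1_{\mathcal E'}(N'_{\ge4})^m\mid\cF]\la(RN)^m$.
\end{lemma}

\begin{proof}
(a) Since $R/d<\min q_a$, every child is a union of intervals $I_a$. So a word is the itinerary of at most one tower of at most one child. A tower with itinerary $(a_i)$ of length at most three contributes at most
$$
3R^2\,\min_i\bl_{a_i}\,\sum_i(1+\gamma/q_{a_i})|z_{a_i}|^2 .
$$
By (G2), a segment of length $l$ meets $\la1+l/x^2$ intervals $I_a$ or $FI_a$ with $\bl_a\ge x$. Applying this twice, the number of itineraries of length at most three which contain $a$ and have $\min\bl_{a_i}\ge x$ is $\la1+\bl_a/x^2$. Multiplying by $x$ and summing over dyadic $x$ with $1\la x\le\bl_a$ gives $\la\bl_a$. This proves (a).

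(b) By Lemma~\ref{lem:markov}, $\E[\ell'_{a'}\mid\cF']\ge1/q'_{a'}$. By Jensen's inequality it suffices to bound the $m$-th moment on $\mathcal E'$ of
$$
\tilde N=\sum_{r(a')\ge4}\ell'_{a'}\,(R+R^2\gamma/q'_{a'})\,|z'_{a'}|^2 .
$$
On $\Omega$ the weight in Lemma~\ref{lem:markov} is at most $2$, so the estimates of section~\ref{sec:corr} apply.

Consider a family of towers of heights at most $Q$, and let $\ell_a^*$ be the length of the part of $I_a$ which they cover. We have $|z'_{a'}|^2\le q'_{a'}\sum_i|z_{a_i}|^2/q_{a_i}$. So this family contributes to $\tilde N$ at most
\begin{equation}\label{eq:CS}
(RQ+R^2\gamma)\sum_a\ell_a^*\,|z_a|^2/q_a,\qquad\text{while}\qquad\sum_a\bl_a|z_a|^2/q_a\le N/\gamma .
\end{equation}
On $\mathcal E'$ all heights are $\la R$, so $\tilde N\la R^2\gamma^{-1}N\max_aE_a$. We may therefore work on $\Omega$. If $\tau$ is small enough, we may also discard any event whose probability is at most an absolute negative power of $d$. We distinguish three kinds of towers.

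\emph{Towers of height at most $R\gamma$.} By \eqref{eq:CS} their contribution is $\la R^2N$. Since $r\ge4$, a point of $I$ in such a tower is sent by $F^2$ or by $F^{-2}$ to a letter with $\bl\ge1/(R\gamma)$. By Lemma~\ref{lem:kick}(b) the mean contribution is $\la R^3\gamma N$. Its $m$-th moment is thus $\la R^{2m+1}\gamma N^m=(RN)^m$.

\emph{Towers with $r>d^c/3$.} A point of $I$ in such a tower has $\lfloor d^c/7\rfloor$ consecutive forward or backward iterates of total height $\la R$. At least half of them lie in letters with $\bl\ge d^{c/2}$. By Lemma~\ref{lem:kick}(b), $\E\ell_a^*\la(d^{-c/2}+\varsigma)\bl_a$. By \eqref{eq:CS} and Markov's inequality, these towers contribute at most $N$ outside an event which may be discarded.

\emph{The remaining towers.} Their weight $R+R^2\gamma/q'$ is at most $2R$. We may assume the conclusion of Theorem~\ref{thm:diff}. For dyadic $n\le d^c/3$ put $z^*=\max_{j\le3n}|\sum_{i<j}U^iz|$. The Rademacher--Menshov dyadic decomposition gives $\|z^*\|^2\la nN$. If $n\le r(a')<2n$, then $|z'_{a'}|\le2z^*\circ F^{-n}$ on each of the sets $F^iI'_{a'}$, $0\le i<n$. These sets are disjoint, so $\sum\ell'_{a'}|z'_{a'}|^2\le4\|z^*\|^2/n\la N$. Summing over $n$ gives a contribution $\la RN$.
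\end{proof}

\section{Elimination of Resonances}\label{sec:res}

We now fix a non-hyperelliptic component. Call $x$ \emph{nice} if its state is good, its lengths lie in $\Omega$, and it has no saddle connection shorter than $d^{-0.9}$.

\begin{lemma}\label{lem:nice}
It is likely that $x$ is nice.
\end{lemma}

\begin{proof}
By $g_t$-invariance it suffices to exclude saddle connections with horizontal component at most $d^{-1.1}$ and vertical component at most $d^{-0.7}$. It is likely that all $\ell_a>d^{-1.1}$ and all $q_a>d^{-0.7}$. Such a saddle connection then crosses $I$ exactly once. It joins zeros attached to the ends of $I$ or to edges with $y_e\le d^{-0.7}$. By (G7), its horizontal component is one of $O(d^{0.8})$ non-trivial signed sums of lengths. Each of these has density $\la1$, so the probability is $\la d^{-0.3}$.
\end{proof}

\subsection{Volume growth in cohomology}
The formula of A.~Eskin, M.~Kontsevich and Zorich shows that $\Lambda:=\lambda_1+\dots+\lambda_g$ is at least $(g-1)/6$. We need this rate of growth on most time intervals of a length smaller than $g$.

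We use the following facts from \cite[\S3]{EKZ}; the first goes back to \cite{KZ97,F02}. Let $\Delta$ be the Laplacian of curvature $-4$ on Teichm\"uller discs. Let $\mathsf P$ be the period matrix, and let $\cD$ be the logarithm of the relative determinant of the flat Laplacian on surfaces of a fixed area.
\begin{itemize}
\item The function $\Phi=-\frac14\Delta\log\det\operatorname{Im}\mathsf P$ takes values in $[0,g]$ and has mean $\Lambda$.
\item $\Delta\cD=4(\kappa_*-\Phi)$, where $\kappa_*=\frac1{12}\sum\frac{k_i(k_i+2)}{k_i+1}\ge\frac{g-1}6$.
\item By \cite[(3.26)]{EKZ}, $-\cD$ equals $\pi/3$ times the sum of the large moduli of cylinders, up to $O_\kappa(1+|\log l|)$. Here $l$ is the length of the shortest saddle connection.
\end{itemize}
It follows that $\cD$ grows at most exponentially on each disc, and by \cite{MS91} that its positive part is integrable.

\begin{lemma}\label{lem:det}
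The values of $\cD$ at two nice points differ by at most $d^{1.95}$.
\end{lemma}

\begin{proof}
Both areas are $(1+o(1))d$, and we rescale them to $d$. The difference is $-\int_0^\infty(\Theta-\Theta')\,dt/t$, where $\Theta$ and $\Theta'$ are the two heat traces. (In \cite{EKZ} the cone points are smoothed in the same way on both surfaces. We let the smoothing radius tend to zero.)

Each surface is cut into $d$ rectangles of total perimeter $\la d$. Dirichlet--Neumann bracketing gives
$$
|\Theta(t)-d/(4\pi t)|\la d\,(1+t^{-1/2}),
$$
and the same for $\Theta'$. So the range $d^{-1.81}\le t\le d^{10}$ contributes $\la d^{1.905}$.

By finite propagation speed, the two wave traces agree up to time $d^{-0.9}/5$, since there they depend only on the area and the cone angles. For $t\le d^{-1.81}$ this gives $|\Theta-\Theta'|\le(d/t)^C\exp(-d^{-1.8}/(Ct))$, so this range contributes $o(1)$. Finally, a simple loop shorter than $d^{-0.9}/2$ bounds a non-positively curved disc. So the Cheeger constant is at least $d^{-2}$, and the range $t\ge d^{10}$ contributes $o(1)$.
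\end{proof}

Let $\sigma_1\ge\dots\ge\sigma_g\ge1$ be the top singular values of $g_s$ on $H^1(M,\R)$ for the Hodge norms, and put $V_s=\sum\log\cosh\log\sigma_i$. Recall that $\sigma_1=e^s$.

\begin{lemma}\label{lem:vol}
Let $s\ge d^{0.97}$. Then $\E V_s\le\Lambda s+o(gs)$, and it is likely that $V_s\ge gs/10$.
\end{lemma}

\begin{proof}
Regard $V$ as a $g$-Lipschitz function on the disc centred at $h$. In the bounded model of the Siegel space centred at $h$ it equals $-\frac12\log\det(1-\mathsf Z\bar{\mathsf Z})$. This differs from $-\frac12\log\det\operatorname{Im}\mathsf P$ by a pluriharmonic function, so $\Delta V=2\Phi$.

Let $B_t$ be the Brownian motion on the discs with generator $\Delta/2$, and let $\mathsf S_t$ be its semigroup. It preserves the Masur--Veech measure. At time $s$ its direction is uniform, and its distance from the centre is $s+O(\sqrt s)$ in $L^1$. By It\^o's formula, $V_s$ has the law of $\int_0^s\Phi(B_t)\,dt$ plus an error $O(g\sqrt s)$ in $L^1$. This proves the first assertion.

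Put $A=d^{1.95}$. By Lemmas~\ref{lem:nice} and~\ref{lem:det} we can normalize $\cD$ so that $|\cD|\le A$ is likely. The integrable function $G=(\cD-A)^+$ satisfies $\Delta G\ge-4g1_{\cD>A}$, by Kato's inequality. So $\mathsf S_tG-G\ge-2g\int_0^t\mathsf S_r1_{\cD>A}\,dr$. The left side has mean zero, hence its $L^1$ norm is $o(gt)$. It is therefore likely that
$$
2\int_0^t\mathsf S_r(\kappa_*-\Phi)\,dr=\mathsf S_t\cD-\cD\le A+\mathsf S_tG-\cD\le2A+o(gt).
$$
For $t=d^{0.96}$ the right side is $o(gt)$.

Cut $[0,s]$ into blocks of length $t$. The integral of $\Phi(B_r)$ over a block lies in $[0,gt]$, and it is likely that its conditional mean, given the past, is at least $(\kappa_*-o(g))t$. The number of blocks tends to infinity. The law of large numbers for bounded martingale differences gives the second assertion.
\end{proof}

\subsection{Resonant times}
Let $\mathcal X_A$ be the part of our component of $\mathcal X$ where the area is $A$. It is a component of a stratum with a marked point, so $g_t$ is mixing on it \cite{Ve86}. By Lemma~\ref{lem:nice}, for a set of $A$ of positive measure niceness is likely on $\mathcal X_A$. We consider only such $A$.

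Put $x_j=g_{j\log R}\,x$. Let $I^{(j)}$ and $q^{(j)}$ be the segment and the heights of $x$ at level $R^j/d$.

\begin{theorem}\label{thm:res}
Fix $\delta>0$ and let $g$ be large. For almost every $x\in\mathcal X_A$ the following holds for all large $n$ and all $0<|\lambda|\le R^n$. There are at most $\delta n$ times $j\le n$ such that $|\lambda|R^j\ge1$ and $\lambda q^{(j)}$ is resonant.
\end{theorem}

\begin{proof}
Close the towers over $I^{(j)}$ into loops along $I^{(j)}$. These loops generate the homology of $M$. Let $\Gamma_j:H^1(M,\R)\to\R^d$ be evaluation on them, so that $q^{(j)}=\Gamma_j[\operatorname{Im}h]$. Let $H_j$ be the Hodge quadratic form at $x_j$. Put $j_*=\lceil d^{0.97}\rceil$ and $s=j_*\log R$. For $j\ge j_*$ let
$$
\cG_j=H_{j-j_*}+H_{j-2j_*}+\cdots,
$$
where the sum is over non-negative indices.

\emph{Step 1: most times reveal many new directions.} We have
$$
a_j:=\log\det(1+\cG_j^{-1}H_j)\le\log\det(1+H_{j-j_*}^{-1}H_j)=2V_s(x_{j-j_*})+2g\log2 .
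$$
The $a_j$ telescope along each residue class modulo $j_*$. By Oseledets' theorem their lower mean is at least $2\Lambda s$. By Lemma~\ref{lem:vol} and the ergodic theorem, the non-negative difference of the two sides has upper mean $o(gs)$. Hence, outside a set of $j$ of upper density $o(1)$, the point $x_j$ is nice and $a_j\ge gs/10$. Call such times \emph{usable}.

The eigenvalues of $\cG_j^{-1}H_j$ are at most $e^{2s}$. So at a usable time at least $g/30$ of them exceed $e^{s/100}$.

At a nice point the loops can be pushed to distance $d^{-1}$ from the zeros with a polynomial increase in length. There a harmonic form is bounded by $Cd$ times its Hodge norm. So $\Gamma_j$ has norm at most $d^C$ with respect to $H_j$. It is injective and integral, and $H^1(M,\Z)$ has Hodge covolume one. The product of its singular values is therefore at least $1$, and all but $g/100$ of them exceed $d^{-200C}$. Thus at a usable time $\Gamma_j\cG_j^{-1}\Gamma_j^*$ has at least $g/50$ eigenvalues larger than $e^{s/200}$.

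\emph{Step 2: a Gaussian filter.} Fix a residue $r\in[0,j_*)$. Let $\omega\in H^1(M,\R)$ be Gaussian with covariance $d^{-C'}H_r^{-1}$. For $j=r+j_*,r+2j_*,\dots$ let $\omega_j$ be $\omega$ plus an independent Gaussian noise with covariance $d^{-C'}H_j^{-1}$. Choose the absolute constant $C'$ so that, at usable times, $\|\Gamma_j(\omega_j-\omega)\|_\infty\le\frac1{100}$ with probability at least $1/2$. Precisions add under Gaussian conditioning. So, given the earlier observations, $\omega_j$ is Gaussian with covariance at least $d^{-C'}\cG_j^{-1}$.

The $\frac3{100}$-resonant twists are covered by $e^{o(d)}$ boxes, each of which confines all but $d/\log d$ coordinates to arcs of length $1/10$. Deleting a coordinate, or conditioning on one, removes at most one large eigenvalue of the covariance. So at a usable time we can choose successively $g/100$ confined coordinates of $\Gamma_j\omega_j$, each with conditional variance at least $1$. A box thus has conditional probability at most $2^{-g/100}$.

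Let $S$ be a set of usable times in the residue class. If $\Gamma_j\omega$ is $\frac2{100}$-resonant for all $j\in S$, then with probability at least $2^{-|S|}$ all the $\Gamma_j\omega_j$, $j\in S$, are $\frac3{100}$-resonant. Therefore
$$
\PP\big(\Gamma_j\omega\text{ is }\tfrac2{100}\text{-resonant for all }j\in S\big)\le2^{-g|S|/200}.
$$
Haar measure on $H^1(M,\R)/H^1(M,\Z)$ is at most $C(x)$ times the law of $\omega$. So the classes which are $\frac2{100}$-resonant at $\delta n/4$ or more usable times $j\le n$ have Haar measure at most
$$
C(x)\,j_*\,2^{n/j_*}\,2^{-g\delta n/(800j_*)}\le C'(x)R^{-10n}.
$$
Here we used that $g/j_*$ is of order $d^{0.03}$.

\emph{Step 3: all frequencies $|\lambda|\ge1$.} For $\lambda\ge1$, multiplication by $\lambda$ sends Lebesgue measure on a bounded set to a measure of uniformly bounded density on the torus. At usable times $j\le n$ we have $\|\Gamma_j\omega\|=O(R^n)$, so it suffices to consider a grid of frequencies of mesh $R^{-2n}$. By the Borel--Cantelli lemma, almost every $\omega$ has the following property. For all large $n$ and all $1\le|\lambda|\le2R^{2n}$, the twist $\lambda\Gamma_j\omega$ is resonant for at most $\delta n/3$ times $j\le n$. By scaling, the same holds for $1\le|\lambda|\le R^{2n}$ and almost every $\omega$ in any hyperplane which does not contain $0$.

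Now let $x'=(h',o')$ vary in a local strong stable leaf of $x$, on which the horizontal periods and the area are fixed. The class $[\operatorname{Im}h']$ ranges over an open subset of such a hyperplane. The distance from $x'_j$ to $x_j$ tends to zero along returns to compact sets \cite{Ve86,F02}. The permutation and the homology classes of the loops are locally constant on an open set of full measure. So they agree for $x_j$ and $x_j'$ at a set of times of density one. By Fubini's theorem, for almost every $x$ there is $n_0(x)$ such that, for $n\ge n_0(x)$ and $1\le|\lambda|\le R^{2n}$, the twist $\lambda q^{(j)}$ is resonant for at most $\delta n/2$ times $j\le n$.

\emph{Step 4: small frequencies.} For a suitable constant $n_*$, the times $i$ with $n_0(x_i)\le n_*$ have positive density. Their gaps up to time $n$ are thus $o(n)$ as $n\to\infty$. We may assume $|\lambda|R^n\ge1$. Let $i$ be the first of these times with $|\lambda|R^i\ge1$, and apply Step 3 to the point $x_i$ and the frequency $\lambda R^i$.
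\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Fix a small $\eps>0$. Let $m=\lceil10/\eps\rceil$, let $\tau$ and $R=d^\tau$ be as in section~\ref{sec:cocycle}, and let $g$ be large. Write $M_{i,j}(\lambda)$ for the cocycle from $I^{(i)}$ to $I^{(j)}$, and put $\Xi_n=R^{-2n}\Z\cap[-R^n,R^n]$. A time $j$ is nice if $x_j$ is nice. In exponents, $C$ denotes an absolute constant.

\begin{lemma}\label{lem:growth}
There is $A$ such that the following holds for almost every $h$ of area $A$, all large $n$ and every $\lambda\in\Xi_n$. There is a point $o\in M$ for which all but $\eps n$ of the times $j\le n$ are nice, and
$$
\|M_{i,j}(\lambda)\|\le R^{(j-i)/2+C\eps n}
$$
for all nice $i\le j\le n$ with $|\lambda|R^i\ge1$. For $\lambda=0$ the bound holds for all nice $i\le j\le n$, modulo $\C q^{(j)}$.
\end{lemma}

\begin{proof}
Start from a basis vector at a time $i\le n$ and iterate the map $z\mapsto z'$ of section~\ref{sec:cocycle}. Let $N_j$ be the value of $N$ at time $j$. For the step from $j$ to $j+1$ define two factors.
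\begin{itemize}
\item $\Psi_j=1+N'_{\ge4}/(RN_j)$ if both states are good and either $\lambda=0$ or $\lambda q^{(j)}$ is not resonant.
\item $\Psi_j'=1+N'_{\le3}/(RN_j)$ if $j$ and $j+1$ are nice.
\end{itemize}
In all other cases, or if $N_j=0$, the factor is $1$.

The variable $\Psi_j$ depends only on the state at time $j+1$. By Lemma~\ref{lem:step}(b), the conditional mean of $\Psi_j^m$ given the state at time $j$ is at most $R$. Hence
$$
\mu\Big(\prod_{i\le j<n}\Psi_j>R^{\eps n}\Big)\le R^{n-m\eps n}\le R^{-9n}.
$$
There are $O(ndR^{3n})$ choices of frequency, starting time and basis vector. So almost surely, for large $n$, all these products are at most $R^{\eps n}$.

Choose $A$ for which this holds almost everywhere on $\mathcal X_A$. By the ergodic theorem, for large $n$ at most $\eps\tau n$ times $j\le n$ fail to be nice. We also apply Theorem~\ref{thm:res} with $\delta=\eps\tau$. For almost every $h$ there is a set $O\subset M$, of at least half the area, on which these three statements hold for all $n\ge n_1(h)$.

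Now fix $h$, $n$ and $\lambda$, and let $o$ be uniform in $M$. Given $I^{(j)}$, a child is selected with probability proportional to its length. If $j$ and $j+1$ are nice, this probability is $\la1/R$ by (G4). By Lemma~\ref{lem:step}(a), the conditional mean of $\Psi'_j$ is $\la1$, hence at most $R^\eps$. The proportion of points $o$ for which one of the products $\prod\Psi_j'$ exceeds $R^{2\eps n}$ is therefore $O(ndR^{-\eps n})$. For large $n$ we can choose $o\in O$ outside this set.

If $j$ and $j+1$ are nice and the hypothesis on $\lambda$ in the definition of $\Psi_j$ holds, then $N_{j+1}\le R\Psi_j\Psi'_jN_j$. In the range considered, at most $3\eps\tau n$ steps are not of this kind. A maximal run of $l$ such steps begins and ends at nice times. At those times $N_j$ is within a factor $d^C$ of $R^{2j}\max_a|z_a/q_a^{(j)}|^2$. So the run multiplies $N$ by at most $d^CR^{2l}$; for $\lambda=0$ the subtractions cost at most a further factor $d^C$ per step. Since $d=R^{1/\tau}$, all these runs together cost at most $R^{C\eps n}$.
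\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement is invariant under scaling, so we take $h$ as in Lemma~\ref{lem:growth}. Let $|f|_1=1$. Implied constants may now depend on $h$ and $\eps$. We prove that, for large $n$, the twisted integral over any orbit segment of length at most $R^n$ is $O(R^{n/2+C\eps n})$. Since $\eps$ is arbitrary, this implies the theorem. By continuity of traces we may assume that the segment does not lie on a separatrix.

A short vertical segment bounds, on at least one side, a flat rectangle of definite width. By the trace theorem, the restriction of $f$ to the segment, extended by zero, is bounded in $H^{1/2-\eps}(\R)$. So the twisted integral over a segment of length $\cT$ is
\begin{equation}\label{eq:triv}
O\big((1+\cT)(1+|\lambda|)^{-1/2+\eps}\big).
\end{equation}
This settles the case $|\lambda|\ge R^n$. The derivative of the integral in $\lambda$ is $O(R^{2n})$, so we may assume $\lambda\in\Xi_n$. Choose $o$ by Lemma~\ref{lem:growth}.

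Let $\zeta^{(j)}_a$ be the average, over the base of the tower $a$ at time $j$, of the twisted integral of $f$ from the bottom to the top of the tower. The integral along any single orbit through the tower differs from $\zeta_a^{(j)}$ by at most $\int_M|\nabla f|=O(1)$. If $i<j$ are consecutive nice times, a tower at time $j$ passes through $O(R^{\eps n})$ towers at time $i$, by (G1). Hence
$$
\zeta^{(j)}=M_{i,j}(\lambda)\zeta^{(i)}+O(R^{\eps n}).
$$

Let $j_0\le n$ be the first nice time with $|\lambda|R^{j_0}\ge1$, or the first nice time if $\lambda=0$. We iterate the last identity and use Lemma~\ref{lem:growth}. For nice $j\in[j_0,n]$ this gives
\begin{equation}\label{eq:zeta}
|\zeta^{(j)}|=O\big(R^{C\eps n}\,(R^{(n-j_0)/2}|\zeta^{(j_0)}|+R^{n/2})\big).
\end{equation}
For $\lambda=0$ this is first obtained modulo $\C q^{(j)}$. The identity $\sum\ell_a^{(j)}\zeta_a^{(j)}=\int_Mf=0$ then bounds the multiple of $q^{(j)}$.

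Cut an orbit segment of length at most $R^n$ at its visits to the segments $I^{(j)}$, for nice $j$ decreasing from $n$ to $j_0$. We obtain $O(R^{\eps n})$ full passages through towers at each such time, and two end pieces of length $O(R^{j_0})$. By \eqref{eq:zeta}, it remains to show that twisted integrals over segments of length $O(R^{j_0})$ are $O(R^{j_0/2+C\eps n})$.

If $\lambda=0$ or $|\lambda|\ge1$, then $j_0\le\eps n$, and \eqref{eq:triv} suffices. In particular the theorem is now proved for $\lambda=0$. If $0<|\lambda|<1$, we integrate by parts and use the case $\lambda=0$. This bounds the twisted integral over a length $\cT\ge1$ by
$$
O\big((1+|\lambda|\cT)\,\cT^{1/2+C\eps}\big).
$$
Since $|\lambda|R^{j_0}=O(R^{\eps n})$, this is the required estimate. If $j_0$ does not exist, then $|\lambda|R^n=O(R^{\eps n})$, and the same bound applies to the whole segment.
\end{proof}

\section{Spectral Measures and Optimality}\label{sec:spec}

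The deductions in this section are standard.

\begin{proof}[Proof of Corollary~\ref{cor:spec}]
By the spectral theorem, for $\cT=1/(2r)$,
\begin{equation}\label{eq:spec}
\sigma_f([\lambda-r,\lambda+r])\le C\,\cT^{-2}\Big\|\int_0^{\cT}e(-\lambda t)f\circ\phi_t\,dt\Big\|_{L^2}^2 .
\end{equation}
This gives the first bound. For the second, majorize the indicator of $[0,\cT]$ by a Gaussian and take Fourier transforms. Partition $\R$ into intervals $J$ of length $1/\cT$. We obtain
$$
\frac1{\cT}\int_0^{\cT}|\langle f\circ\phi_t,f'\rangle|^2dt\le C\sum_J|\sigma_{f,f'}|(J)^2\le C\sum_J\sigma_f(J)\sigma_{f'}(J)\le C\|f'\|^2_{L^2}\max_J\sigma_f(J).
$$
For the third, write $G=\sum f_n(x)e(ny)$. Apply \eqref{eq:main} to $f_n-\int f_n$ at the frequency $n\lambda$, and integrate the constants directly. The sum $\sum|f_n|_1$ is at most $C_s\|G\|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
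If $\alpha(\mathcal C)>1/2$, then \eqref{eq:spec} gives $\sigma_f(J)=o(|J|)$ uniformly over short intervals $J$. This forces $\sigma_f=0$, which is false for $f\ne0$. The non-hyperelliptic limit now follows from Theorem~\ref{thm:main}.

By \cite{F02}, almost every $h$ admits a function of zero average in $H^1(M)$ whose ergodic integrals have upper growth exponent $\lambda_2$. Hence $\alpha(\mathcal C)\le1-\lambda_2$. Along the hyperelliptic components $\lambda_2\to1$, by \cite[\S5]{EKMZ}.
\end{proof}

\begin{thebibliography}{CMSZ}
\bibitem[Ag20]{Ag20} A.~Aggarwal, Large genus asymptotics for volumes of strata of Abelian differentials, with an appendix by A.~Zorich, {\it J. Amer. Math. Soc.} {\bf 33} (2020), 941--989.
\bibitem[ACF]{ACF} F.~Arana-Herrera, J.~Chaika and G.~Forni, Weak mixing in rational billiards, arXiv:2410.11117.
\bibitem[AEZ]{AEZ} J.~Athreya, A.~Eskin and A.~Zorich, Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\mathbb C\mathrm P^1$, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016), 1311--1386.
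\bibitem[AF07]{AF07} A.~Avila and G.~Forni, Weak mixing for interval exchange transformations and translation flows, {\it Ann. of Math.} {\bf 165} (2007), 637--664.
\bibitem[AFS]{AFS} A.~Avila, G.~Forni and P.~Safaee, Quantitative weak mixing for interval exchange transformations, {\it Geom. Funct. Anal.} {\bf 33} (2023), 1--56.
\bibitem[Bo80]{Bo80} G.~Boccara, Nombre de repr\'esentations d'une permutation comme produit de deux cycles de longueurs donn\'ees, {\it Discrete Math.} {\bf 29} (1980), 105--134.
\bibitem[BCS]{BCS} C.~Bordenave, P.~Caputo and J.~Salez, Random walk on sparse random digraphs, {\it Probab. Theory Related Fields} {\bf 170} (2018), 933--960.
\bibitem[BrSh]{BrSh} A.~Broder and E.~Shamir, On the second eigenvalue of random regular graphs, {\it 28th Annual Symposium on Foundations of Computer Science} (1987), 286--294.
\bibitem[BS18]{BS18} A.~I.~Bufetov and B.~Solomyak, The H\"older property for the spectrum of translation flows in genus two, {\it Israel J. Math.} {\bf 223} (2018), 205--259.
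\bibitem[BS21]{BS21} A.~I.~Bufetov and B.~Solomyak, H\"older regularity for the spectrum of translation flows, {\it J. \'Ec. polytech. Math.} {\bf 8} (2021), 279--310.
\bibitem[CMSZ]{CMSZ} D.~Chen, M.~M\"oller, A.~Sauvaget and D.~Zagier, Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials, {\it Invent. Math.} {\bf 222} (2020), 283--373.
\bibitem[EKMZ]{EKMZ} A.~Eskin, M.~Kontsevich, M.~M\"oller and A.~Zorich, Lower bounds for Lyapunov exponents of flat bundles on curves, {\it Geom. Topol.} {\bf 22} (2018), 2299--2338.
\bibitem[EKZ]{EKZ} A.~Eskin, M.~Kontsevich and A.~Zorich, Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow, {\it Publ. Math. IH\'ES} {\bf 120} (2014), 207--333; arXiv:1112.5872.
\bibitem[F02]{F02} G.~Forni, Deviation of ergodic averages for area-preserving flows on surfaces of higher genus, {\it Ann. of Math.} {\bf 155} (2002), 1--103.
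\bibitem[F22]{F22} G.~Forni, Twisted translation flows and effective weak mixing, {\it J. Eur. Math. Soc.} {\bf 24} (2022), 4225--4276; arXiv:1908.11040.
\bibitem[KZ97]{KZ97} M.~Kontsevich and A.~Zorich, Lyapunov exponents and Hodge theory, arXiv:hep-th/9701164.
\bibitem[KZ03]{KZ03} M.~Kontsevich and A.~Zorich, Connected components of the moduli spaces of Abelian differentials with prescribed singularities, {\it Invent. Math.} {\bf 153} (2003), 631--678.
\bibitem[Ma82]{Ma82} H.~Masur, Interval exchange transformations and measured foliations, {\it Ann. of Math.} {\bf 115} (1982), 169--200.
\bibitem[MS91]{MS91} H.~Masur and J.~Smillie, Hausdorff dimension of sets of nonergodic measured foliations, {\it Ann. of Math.} {\bf 134} (1991), 455--543.
\bibitem[RW]{RW} R.~W.~Robinson and N.~C.~Wormald, Almost all regular graphs are Hamiltonian, {\it Random Structures Algorithms} {\bf 5} (1994), 363--374.
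\bibitem[Sa11]{Sa11} C.~Sabot, Random walks in random Dirichlet environment are transient in dimension $d\ge3$, {\it Probab. Theory Related Fields} {\bf 151} (2011), 297--317.
\bibitem[Ve82]{Ve82} W.~A.~Veech, Gauss measures for transformations on the space of interval exchange maps, {\it Ann. of Math.} {\bf 115} (1982), 201--242.
\bibitem[Ve86]{Ve86} W.~A.~Veech, The Teichm\"uller geodesic flow, {\it Ann. of Math.} {\bf 124} (1986), 441--530.
\bibitem[Zo97]{Zo97} A.~Zorich, Deviation for interval exchange transformations, {\it Ergodic Theory Dynam. Systems} {\bf 17} (1997), 1477--1499.
\end{thebibliography}

\end{document}
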